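\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def \T {\mathbb{T}}
\def \N {\mathbb{N}}
\def \C {\mathbb{C}}
\def \Z {\mathbb{Z}}
\def \R {\mathbb{R}}
\def \E {\mathbb{E}}
\def \I {\mathcal{I}}
\def \ep {\epsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Skew products and the spectral problem]{Correlation sequences from distal skew products and the spectral problem of Frantzikinakis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37A30; Secondary: 37A44, 05D10}
\keywords{multiple correlation sequences; nilsequences; equidistribution; multiple recurrence}

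\begin{abstract}
Frantzikinakis asked whether every multiple correlation sequence is, up to a small uniform error, an integral combination of generalized nilsequences. We show that the answer is negative for three or more commuting transformations, even when nilsequences of all steps are allowed. We also construct a sequence of integers, with growth as close to linear as we wish, which is equidistributed in every connected minimal nilsystem and along which every nilsequence has a mean, but which is bad for both convergence and recurrence of three commuting transformations. This disproves his conjecture that nilsequences decide the convergence of multiple ergodic averages along arbitrary subsequences.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The spectral problem}\

\medskip

Let $T_1,\ldots,T_\ell$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$, and let $f_0,\ldots,f_\ell\in L^\infty(\mu)$. Writing $Tf=f\circ T$, one forms the {\em multiple correlation sequence}
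\begin{equation}\label{corr}
 C(n_1,\ldots,n_\ell)=\int f_0\cdot T_1^{n_1}f_1\cdots T_\ell^{n_\ell}f_\ell\, d\mu .
\end{equation}
For $\ell=1$ the spectral theorem gives $C(n)=\int_\T e(nt)\,d\sigma(t)$, where $e(t)=\exp(2\pi i t)$ and $\sigma$ is a complex measure. For larger $\ell$ the natural candidates to replace the exponentials are the {\em generalized nilsequences}. They come from evaluating Riemann integrable functions along orbits of nilsystems (Definition \ref{de-nil}).

An {\em integral combination} of generalized nilsequences on $\Z^d$ is a sequence
\begin{equation}\label{intcomb}
 \psi(n)=\int_\Omega \psi_\omega(n)\,d\sigma(\omega),\qquad \int_\Omega\|\psi_\omega\|_\infty\, d|\sigma|(\omega)<\infty .
\end{equation}
Here $\sigma$ is a complex measure, each $\psi_\omega$ is a generalized nilsequence, and $\omega\mapsto\psi_\omega(n)$ is measurable for each $n$. We put no bound on the steps of the $\psi_\omega$, and we write $\I(\Z^d)$ for the closure in $l^\infty(\Z^d)$ of the set of sequences \eqref{intcomb}. The list of open problems \cite{Fr16} of Frantzikinakis begins with the following one.

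\medskip

\noindent {\bf Spectral Problem \cite[Problem 1]{Fr16}:}\ {\em Is every sequence \eqref{corr} an integral combination of generalized $\ell$-step nilsequences in $\ell$ variables, at least up to an arbitrarily small uniform error?}

\medskip

If one allows errors that tend to zero in density, the structure of correlation sequences is now understood. Bergelson, Host and Kra \cite{BHK} proved that $C(n,\ldots,n)$ is a nilsequence plus such an error when $T_i=T^i$ and $T$ is ergodic. Leibman \cite{L10,L15} treated polynomial iterates and removed ergodicity. Huang, Lian, Shao and Ye \cite{HLSY} obtained the decomposition for polynomial matrix coefficients of nilpotent groups of unitary operators. For commuting transformations, an approximate form is due to Frantzikinakis \cite{Fr15} and the exact form to Leng \cite{Leng}. Andreevski and Hern\'andez \cite{AH} have extended it to polynomial iterates in nilpotent groups.

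The Spectral Problem concerns what these theorems discard. The closest earlier result is that of Bri\"et and Green \cite{BG}. They found a sequence $\int f_0\cdot T^nf_1\cdot T^{2n}f_2\,d\mu$ which is not a uniform limit of integral combinations of $2$-step nilsequences defined by {\em continuous} functions. As they explain, their sequence agrees with a generalized nilsequence on the sparse set that their proof uses, so the problem itself remained open. For recent related work, in particular on nilsystems, see Shalom \cite{Sh1,Sh2}.

\subsection{The problem from the viewpoint of subsequences}\

\medskip

Let $(r_n)$ be a strictly increasing sequence of positive integers. When $r_n=O(n)$, errors that are small in density do not affect averages along $(r_n)$. Under this hypothesis Frantzikinakis proved the statement below \cite[Theorem 1.6]{Fr15}, and he conjectured that the hypothesis can be dropped.

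\medskip

\noindent {\bf Convergence Conjecture \cite[Conjecture 1]{Fr15}:}\ {\em If $\frac1N\sum_{n\le N}\psi(r_n)$ converges for every nilsequence $\psi$, then $\frac1N\sum_{n\le N}C(r_n,\ldots,r_n)$ converges for every sequence $C$ of the form \eqref{corr}.}

\medskip

A version with generalized nilsequences is in \cite[Problem 3]{Fr16}. The companion question on recurrence may be stated as follows. In its original form, equidistribution is assumed only for $\ell$-step nilmanifolds.

\medskip

\noindent {\bf Recurrence Problem \cite[Problem 4]{Fr16}:}\ {\em Suppose that $(T^{r_n}x)$ is equidistributed for every point $x$ of every connected minimal nilsystem, and that $\{n: q\mid r_n\}$ has positive upper density for every $q\in\N$. Given commuting $T_1,\ldots,T_\ell$ and a set $A$ with $\mu(A)>0$, must
$$\mu(A\cap T_1^{-r_n}A\cap\ldots\cap T_\ell^{-r_n}A)>0$$
for some $n$?}

\medskip

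Alweiss \cite{Al} constructed a set of integers which is recurrent for all nilsystems but is not a set of multiple recurrence. His theorem does not address equidistribution or convergence.

\subsection{Main results of the paper}\

\medskip

We answer all three questions in the negative for every $\ell\ge3$.

\medskip

\noindent {\bf Theorem A.} {\em
\begin{enumerate}
\item For each $\ell\ge 3$ there are an ergodic system $(X,\mu,T)$ and functions $f_0,\ldots,f_\ell$ of modulus one such that the sequence \eqref{corr}, with $T_1=\ldots=T_\ell=T$, has distance at least $1/10$ from $\I(\Z^\ell)$.
\item There are commuting $T_1,T_2,T_3$ and functions $f_0,\ldots,f_3$ of modulus one such that $n\mapsto C(n,n,n)$ has distance at least $1/10$ from $\I(\Z)$.
\end{enumerate}}

\medskip

\noindent {\bf Theorem B.} {\em Let $W(n)\to\infty$. There is a strictly increasing sequence $(r_n)$ of positive integers, with $r_n\le nW(n)$ for all large $n$, which has the following properties.
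\begin{enumerate}
\item The limit of $\frac1N\sum_{n\le N}\psi(r_n)$ exists for every $\psi\in\I(\Z)$. It is positive if $\psi\ge0$ is a basic nilsequence with $\psi(0)>0$. In particular, $\{n:q\mid r_n\}$ has positive density for each $q\in\N$.
\item The sequence $(T^{r_n}x)$ is equidistributed for every point $x$ of every connected minimal nilsystem.
\item For some commuting $T_1,T_2,T_3$ and some $f_0,\ldots,f_3\in L^\infty(\mu)$, the averages $\frac1N\sum_{n\le N}C(r_n,r_n,r_n)$ diverge.
\item For some commuting $T_1,T_2,T_3$ and some set $A$ with $\mu(A)>0$,
$$A\cap T_1^{-r_n}A\cap T_2^{-r_n}A\cap T_3^{-r_n}A=\emptyset\quad\text{for all } n.$$
Moreover, some finite colouring of $\Z^3$ has no monochromatic set of the form $\{v,v+r_n{\bf e}_1,v+r_n{\bf e}_2,v+r_n{\bf e}_3\}$.
\end{enumerate}}

\medskip

Adding identity maps and constant functions extends (3) and (4) to any $\ell>3$. This gives the following.

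\begin{cor}
For each $\ell\ge3$, the Spectral Problem and the Recurrence Problem have negative answers, and the Convergence Conjecture is false. The hypothesis $r_n=O(n)$ in \cite[Theorem 1.6]{Fr15} cannot be relaxed to $r_n=O(nW(n))$ for any $W(n)\to\infty$.
\end{cor}

Both theorems rest on a mean value property of $\I(\Z^d)$. A {\em digit system} in $\Z^d$ consists of integers $Q_j\ge2$ and finite sets $D_j\subset\Z^d$ containing $0$, for $j\in\N$. We put $N_0=1$ and $N_j=Q_1\cdots Q_j$, and we require that every positive integer divide some $N_j$. Let $\nu_j$ be the law of
$$N_0\delta_1+N_1\delta_2+\ldots+N_{j-1}\delta_j,$$
where the $\delta_t\in D_t$ are independent and uniformly distributed. The digit system {\em has a gap} if there is $\rho<1$ such that, for all $j$ and all $\eta\in\T^d$,
\begin{equation}\label{gap}
 \Big|\frac1{|D_j|}\sum_{\delta\in D_j}e(\delta\cdot\eta)\Big|\le\rho\qquad\text{whenever }\ \|\eta\|\ge\frac1{2Q_j}.
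\end{equation}
Here $\|\eta\|$ is the largest distance from a coordinate of $\eta$ to $\Z$.

\medskip

\noindent {\bf Theorem C.} {\em Fix a digit system in $\Z^d$ with a gap. For each $\psi\in\I(\Z^d)$ there is a number $M(\psi)$ such that
\begin{equation}\label{mean}
 \lim_{j\to\infty}\ \sup_{m\in\Z^d}\Big|\int\psi(n+N_jm)\,d\nu_j(n)-M(\psi)\Big|=0.
\end{equation}
If $\psi(n)=F(T^nx)$ with $F$ continuous on a connected minimal nilsystem, then $M(\psi)$ is the Haar integral of $F$. If $\psi\ge0$ is a basic nilsequence with $\psi(0)>0$, then $M(\psi)>0$.}

\medskip

One step in the proof of Theorem C (Proposition \ref{unitary}) follows \cite[Section 6]{HLSY}, which develops the classical argument of Wiener. There a matrix coefficient is written by Bochner's theorem as an integral of polynomial phases. The rational part is split off, and Weyl's theorem with dominated convergence shows that the rest vanishes on average. We replace Weyl's theorem by a consequence of \eqref{gap} and apply this argument at each level of a nilmanifold. The same use of dominated convergence then turns \eqref{mean} into a necessary condition for a spectral representation. Our main construction is a correlation sequence which violates this condition.

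Some other ingredients also have precedents. The Cauchy--Schwarz step along a sum of independent digits is of the kind used for IP sets by Kra and Shalom \cite{KS}. Skew products whose cocycle is a lacunary sum of coboundaries go back to Furstenberg \cite{F61}. Colourings that exclude a pattern by means of a linear relation are familiar from Euclidean Ramsey theory \cite{EGMRSS}.

\begin{rem}
We do not decide the case $\ell=2$, nor the case of the one-variable sequences $\int f_0\cdot T^nf_1\cdots T^{\ell n}f_\ell\,d\mu$. The proof also uses that a nilmanifold has finitely many components. It therefore says nothing about the variant of the Spectral Problem that admits Riemann integrable functions on inverse limits of nilmanifolds.
\end{rem}

\subsection{Organization of the paper}\

\medskip

Section \ref{sec-pre} collects the facts on nilsystems that we need. Section \ref{sec-curve} explains the idea of the construction and builds the digit sets. Assuming Theorem C, we prove Theorem A in Section \ref{sec-A} and Theorem B in Section \ref{sec-B}. The proof of Theorem C is independent of these constructions. It begins with characters and unitary operators in Section \ref{sec-comm} and is completed in Section \ref{sec-nil}.

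\section{Preliminaries}\label{sec-pre}

We write $\T=\R/\Z$, and $|k|$ for the maximum norm of $k\in\R^d$. The average over a finite set $D$ is denoted by $\E_{\delta\in D}$.

\subsection{Nilsystems}\

\medskip

An {\em $s$-step nilmanifold} is a quotient $X=G/\Gamma$ of an $s$-step nilpotent Lie group by a discrete cocompact subgroup. A $0$-step nilmanifold is a point. The Haar probability measure of $X$ is denoted by $m_X$. A homomorphism $n\mapsto b(n)$ from a group $H\cong\Z^d$ to $G$ defines an action $T^nx=b(n)x$, and $X$ with this action is a {\em nilsystem}. We use two standard facts; see \cite{L05a,L05b} and \cite[Chapters 10 and 11]{HK}.

\begin{thm}\label{facts}
\begin{enumerate}
\item Every orbit closure in a nilsystem is isomorphic to a minimal nilsystem. On a minimal nilsystem, the Haar measure is the only invariant probability measure.
\item Let $X=G/\Gamma$ be $s$-step with $s\ge1$, and let $G_s$ be the $s$-th term of the lower central series of $G=G_1$. Then $Z=G_s/(G_s\cap\Gamma)$ is a compact abelian group. It acts on $X$, preserves $m_X$ and commutes with $G$. The quotient $X/Z$ is an $(s-1)$-step nilmanifold for $G/G_s$, and its Haar measure is the image of $m_X$.
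\end{enumerate}
\end{thm}

\begin{lem}\label{components}
Let $X$ be a minimal nilsystem for $H$, with $r$ connected components. Let $H'\subset H$ be a subgroup of finite index which preserves each component. Then each component $X'$ is a minimal nilsystem for $H'$, and $m_{X'}=r\,m_X|_{X'}$.

In particular, if $X$ is connected, then every subgroup of finite index in $H$ acts minimally and ergodically.
\end{lem}

\begin{proof}
The stabilizer of $X'$ in $G$ is an open subgroup which contains $b(H')$. It acts transitively on $X'$ with discrete point stabilizers. So $X'$ is a nilsystem for $H'$,and its Haar measure is as stated because $G$ permutes the components transitively.

Take an $H'$-minimal subset of $X$. Its translates under $H$ are finitely many disjoint $H'$-minimal sets, and they cover $X$. Each of them is therefore open and closed, so it is a union of components. Since the components are $H'$-invariant, each translate is a single component.
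\end{proof}

\subsection{Generalized nilsequences}\

\medskip

A real function $F$ on a nilmanifold $X$ is {\em Riemann integrable} if for every $\ep>0$ there are continuous $F^-\le F\le F^+$ with $\int(F^+-F^-)\,dm_X<\ep$. A complex function is Riemann integrable if its real and imaginary parts are.

\begin{de}\label{de-nil}
Let $X$ be a minimal nilsystem for $\Z^d$ and let $x\in X$. The sequence $n\mapsto F(T^nx)$ is a {\em basic nilsequence} if $F$ is continuous, and a {\em basic generalized nilsequence} if $F$ is Riemann integrable. Uniform limits of such sequences are called {\em nilsequences} and {\em generalized nilsequences}, respectively.
\end{de}

\begin{rem}
\begin{enumerate}
\item For continuous $F$, minimality is no restriction, by Theorem \ref{facts}. For Riemann integrable $F$ it says that integrability refers to the orbit closure. Without this convention every bounded sequence would qualify, since one could place an infinite orbit inside a closed null set.
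\item The integrability condition in \eqref{intcomb} is needed for a similar reason: the indicator of a point of $\Z^d$ is a generalized nilsequence.
\item In \cite{AH} the term ``generalized nilsequence'' denotes what we call a nilsequence.
\end{enumerate}
\end{rem}

\section{A curve in the three-dimensional torus}\label{sec-curve}

\subsection{The idea of the construction}\

\medskip

Put $\zeta=e(1/6)$, so that $\zeta+\bar\zeta=1$. Let
$$(a_0,a_1,a_2,a_3)=(-2,1,\zeta,\bar\zeta),\qquad P(\theta)=a_0+\sum_{i=1}^3a_ie(\theta_i).$$
We regard $P$ as a function on $\T^3$ or on $\R^3$. Then
\begin{equation}\label{lip}
 P(0)=\sum_{i=0}^3a_i=0,\qquad |P(\theta)-P(\theta')|\le20\|\theta-\theta'\|.
\end{equation}

If $P(\theta)=0$, then the values of $e(\cdot)$ at $x,x+\theta_1,x+\theta_2,x+\theta_3$ satisfy the linear relation with coefficients $a_i$, whatever $x$ is. We will add up such exponentials at infinitely many scales. The resulting correlation sequence is close to $1$ when every digit of $n$ lies near the zero set of $P$, and it drops if a single digit is moved away.

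A zero of $P$ describes a closed quadrilateral with sides $2,1,1,1$. A quadrilateral can flex, so the zeros form a curve. We will see that this curve bends enough for the digits near it to satisfy \eqref{gap}. By Theorem C, the averages of a sequence in $\I(\Z^d)$ are then insensitive to the highest digit, whereas those of our correlation sequence are not. A triangle is rigid, which is why we need $\ell\ge3$.

\subsection{Three arcs}\

\medskip

Consider the points
$$p_1=(0,0,0),\qquad p_2=(-\tfrac16,-\tfrac16,\tfrac13),\qquad p_3=(\tfrac16,-\tfrac13,\tfrac16).$$
At these points the vector $z=(a_ie(\theta_i))_{i=1}^3$ equals $(1,\zeta,\bar\zeta)$, $(\bar\zeta,1,\zeta)$ and $(\zeta,\bar\zeta,1)$, respectively. Hence $P$ vanishes there. The differential of $P$ is $w\mapsto2\pi i(z_1w_1+z_2w_2+z_3w_3)$, and its kernels at the three points are spanned by
\begin{equation}\label{tangents}
 (1,-1,-1),\qquad(1,-1,1),\qquad(1,1,-1).
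\end{equation}
These vectors have determinant $-4$, so they are linearly independent.

In each case $z_2$ and $z_3$ are linearly independent over $\R$. The implicit function theorem gives smooth arcs
$$\gamma_i(t)=(t,u_i(t),v_i(t)),\qquad t\in I_i,\quad i=1,2,3,$$
on which $P=0$. Here $I_i$ is a closed interval of length $\tau$, and at its midpoint $\gamma_i$ passes through $p_i$ with the corresponding velocity in \eqref{tangents}. Fix $\tau>0$ so small that:
\begin{itemize}
\item $|\gamma_i(t)-p_i|\le1/100$ for $t\in I_i$;
\item for some $c_0>0$, every $k\in\R^3$ admits an index $i$ with $|k\cdot\gamma_i'(t)|\ge c_0|k|$ for all $t\in I_i$.
\end{itemize}
The second condition can be met because the vectors \eqref{tangents} span $\R^3$. Put
$$g_i(k)=\frac1\tau\int_{I_i}e(k\cdot\gamma_i(t))\,dt,\qquad g(k)=\frac13\sum_{i=1}^3|g_i(k)|.$$

\begin{lem}
The number $\rho_0=\sup\{g(k):k\in\R^3,\ |k|\ge1/2\}$ is less than $1$.
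\end{lem}

\begin{proof}
Given $k\ne0$, choose $i$ as in the second condition. The phase $k\cdot\gamma_i$ is continuous and not constant, so $|g_i(k)|<1$. Its first derivative has modulus at least $c_0|k|$, and its second derivative is $O(|k|)$. Integration by parts gives $g_i(k)=O(1/|k|)$. Thus $g(k)<1$ for $k\neq0$, and $\limsup_{|k|\to\infty}g(k)\le2/3$. Since $g$ is continuous, the lemma follows.
\end{proof}

\subsection{Digits near the curve}\

\medskip

Fix $\rho$ with $\max\{\rho_0,3/4\}<\rho<1$. The important point in the next lemma is that $\rho$ does not depend on $\ep$.

\begin{lem}\label{digits}
For each $0<\ep<1/10$ there are $c(\ep)>0$ and $L(\ep)$ with the following property. For every integer $L\ge L(\ep)$ there is a set $\Delta\subset\Z^3\cap(-L/2,L/2)^3$ such that
\begin{enumerate}
\item $0\in\Delta$ and $|\Delta|\ge c(\ep)L^3$;
\item $|P(\delta/L)|\le\ep/2$ for all $\delta\in\Delta$;
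\item $|\E_{\delta\in\Delta}\,e(\delta\cdot\eta)|\le\rho$ for all $\eta\in\T^3$ with $\|\eta\|\ge1/(2L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s=\ep/40$, $L\ge1/s$ and $B=\lceil sL\rceil$. Let $\Delta^{(i)}$ be the set of points
$$\big(m,\ \lfloor Lu_i(m/L)\rfloor+a,\ \lfloor Lv_i(m/L)\rfloor+b\big),$$
where $m\in\Z\cap LI_i$ and $a,b\in\{0,\ldots,B-1\}$. Different triples $(m,a,b)$ give different points. Put $\Delta=\Delta^{(1)}\cup\Delta^{(2)}\cup\Delta^{(3)}$.

Each such point $\delta$ satisfies $|\delta/L-\gamma_i(m/L)|\le s$. So the three sets are disjoint and lie in $(-L/2,L/2)^3$, and (2) follows from \eqref{lip}. We have $0\in\Delta^{(1)}$, and $|\Delta^{(i)}|=(\tau s^2+o(1))L^3$ as $L\to\infty$. This gives (1) with $c(\ep)=\tau s^2$.

Suppose that (3) fails along a sequence $L\to\infty$, at points $\eta=\eta(L)\in[-1/2,1/2]^3$. Put $k=L\eta$, so that $|k|\ge1/2$. The average of $e(\delta\cdot\eta)$ over $\Delta^{(i)}$ is the product of three averages, over $m$, $a$ and $b$. If $|k_2|\ge1/s$, then the average over $a$ has modulus at most $1/(2B|\eta_2|)\le1/2<\rho$. The same applies to $k_3$ and $b$. Hence $|k_2|,|k_3|<1/s$ along our sequence.

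Removing the integer parts now changes the phase by $O(1/(sL))$. Therefore
$$\rho<\frac13\sum_{i=1}^3|A_i|+o(1),\qquad A_i=\E_{m\in\Z\cap LI_i}\,e\big(k\cdot\gamma_i(m/L)\big).$$
After passing to a subsequence, one of two cases occurs.

\medskip

\noindent {\bf Case I:} {\em $k$ tends to a limit $k_\infty$.} The $A_i$ are Riemann sums, and they tend to $g_i(k_\infty)$. Thus $\rho\le g(k_\infty)\le\rho_0$, a contradiction.

\medskip

\noindent {\bf Case II:} {\em $|k_1|\to\infty$.} Sums of $e(\eta_1m)$ over intervals have modulus at most $L/(2|k_1|)$. The sequence $m\mapsto e(k_2u_i(m/L)+k_3v_i(m/L))$ has total variation $O(1/s)$. Summation by parts gives $A_i\to0$, which is again a contradiction.
\end{proof}

\section{Distal skew products: Proof of Theorem A}\label{sec-A}

\subsection{Two digit systems}\label{sub-two}\

\medskip

Let $\ep_j=10^{-3}2^{-j}$. Choose integers $L_j$ such that
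\begin{equation}\label{Lj}
 j\mid L_j,\qquad L_j\ge L(\ep_j),\qquad L_j\ge40/\ep_j .
\end{equation}
Let $\Delta_j$ be the set given by Lemma \ref{digits} for $\ep_j$ and $L_j$.

Choose $t^*\in(0,1/4)$ with $|e(t^*)-1|=1/2$. The point $\theta^*=(t^*,0,0)$ satisfies $|P(\theta^*)|=1/2$. Put
$$\Delta_j^*=\{\delta\in\Z^3:|\delta/L_j-\theta^*|\le\ep_j/40\}.$$
This set lies in $(-L_j/2,L_j/2)^3$. By \eqref{Lj} it has at least $(\ep_jL_j/40)^3$ elements, and it contains a point with three positive coordinates.

We treat two settings together, one for each part of Theorem A. In both, $N_j=Q_1\cdots Q_j$ and $i\in\{1,2,3\}$.
\begin{itemize}
\item[(I)] $d=3$, \ $Q_j=L_j$, \ $\iota_j(\delta)=\delta$, \ $\alpha_{j,i}=1/N_j$.
\item[(II)] $d=1$, \ $Q_j=L_j^3$, \ $\iota_j(\delta)=\delta_1+L_j\delta_2+L_j^2\delta_3$, \ $\alpha_{j,i}=1/(N_{j-1}L_j^i)$.
\end{itemize}
On $\Z^3\cap(-L_j/2,L_j/2)^3$ the map $\iota_j$ is injective and satisfies $|\iota_j(\delta)|\le(Q_j-1)/2$.

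\begin{lem}\label{hasgap}
In both settings, the integers $Q_j$ and the sets $D_j=\iota_j(\Delta_j)$ form a digit system with a gap.
\end{lem}

\begin{proof}
We have $0\in D_j$ and $j\mid N_j$. In setting (I), \eqref{gap} is Lemma \ref{digits}(3). In setting (II), write $L=L_j$ and suppose $\|\eta\|\ge1/(2L^3)$. If $\|\eta\|$ and $\|L\eta\|$ are both less than $1/(2L)$, then $\|L^2\eta\|=L^2\|\eta\|\ge1/(2L)$. So Lemma \ref{digits}(3) always applies to $(\eta,L\eta,L^2\eta)$, and it gives \eqref{gap}.
\end{proof}

Define subsets of $\Z^d$ by $K_0=\{0\}$ and
$$K_j=K_{j-1}+N_{j-1}\iota_j(\Delta_j),\qquad K_j^*=K_{j-1}+N_{j-1}\iota_j(\Delta_j^*).$$
By induction, both sets lie in $\{n:|n|<N_j/2\}$, and each of their elements has only one representation as such a sum. In particular, $\nu_j$ is the uniform measure on $K_j$.

In setting (I) we write $n=(n_1,n_2,n_3)$, and in setting (II) we put $n_1=n_2=n_3=n$. Define a homomorphism
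$$\theta^{(j)}:\Z^d\to\T^3,\qquad\theta^{(j)}(n)=(n_1\alpha_{j,1},n_2\alpha_{j,2},n_3\alpha_{j,3}).$$
It vanishes on $N_j\Z^d$, and
\begin{equation}\label{slow}
 \|\theta^{(j)}(n)\|\le\frac{|n|}{N_{j-1}L_j}.
\end{equation}

\begin{de}
A point $n\in\Z^d$ is {\em flat at level $j$} if $|P(\theta^{(j)}(n))|\le\ep_j$. It is {\em marked at level $j$} if $\big|\,|P(\theta^{(j)}(n))|-1/2\,\big|\le\ep_j$.
\end{de}

\begin{lem}\label{levels}
\begin{enumerate}
\item If $|n|\le2N_j$, then $n$ is flat at all levels greater than $j$.
\item The points of $K_j+N_j\Z^d$ are flat at levels $1,\ldots,j$.
\item The points of $K_j^*+N_j\Z^d$ are flat at levels $1,\ldots,j-1$ and marked at level $j$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t>j$ and $|n|\le 2N_j$, \eqref{slow} and \eqref{Lj} give $\|\theta^{(t)}(n)\|\le2/L_t\le\ep_t/20$. So (1) follows from \eqref{lip}.

Let $|h|\le N_{j-1}/2$ and $|\delta|<L_j/2$. We claim that
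\begin{equation}\label{read}
 \big\|\theta^{(j)}\big(h+N_{j-1}\iota_j(\delta)\big)-\delta/L_j\big\|\le1/L_j\le\ep_j/40 .
\end{equation}
In setting (I) the difference is $h/N_j$. In setting (II), consider the $i$-th coordinate. The entries $\delta_k$ with $k>i$ contribute integers, and $\delta_i$ contributes $\delta_i/L_j$. The remaining entries and $h$ contribute at most $\frac12(L_j^{-1}+L_j^{-2}+L_j^{-3})\le1/L_j$ in modulus. This proves \eqref{read}.

By \eqref{read}, \eqref{lip} and Lemma \ref{digits}(2), the points of $K_j+N_j\Z^d$ are flat at level $j$. For $n\in K_j^*+N_j\Z^d$ we get $\|\theta^{(j)}(n)-\theta^*\|\le\ep_j/20$, so $n$ is marked at level $j$. Both sets lie in $K_{j-1}+N_{j-1}\Z^d$, and the assertions on lower levels follow by induction.
\end{proof}

\subsection{The systems}\

\medskip

Let $\Lambda=\Z+\Z\zeta$ be the ring of Eisenstein integers, and give the torus $\C/\Lambda$ the quotient metric. Every nonzero element of $\Lambda$ has modulus at least $1$. Since $a_i\in\Lambda$, multiplication by $a_i$ is defined on $\C/\Lambda$, and it is an isometry for $i=1,2,3$. Also, $\chi(y)=e(2\re y)$ is a character of $\C/\Lambda$.

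Fix a set $J\subset\N$. For $i=1,2,3$ define a map of $\T^\N\times\C/\Lambda$ by
$$T_i(x,y)=\Big((x_j+\alpha_{j,i})_{j\in\N},\ y+\sum_{j\in J}e(x_j)\big(e(\alpha_{j,i})-1\big)\Big).$$
The series converges uniformly because $\sum_j\alpha_{j,i}<\infty$, so $T_i$ is a homeomorphism. Both $T_iT_k$ and $T_kT_i$ add $\sum_{j\in J}e(x_j)(e(\alpha_{j,i}+\alpha_{j,k})-1)$ to $y$, so the three maps commute. The action is a compact group extension of a rotation, and hence it is distal. In setting (I) we have $T_1=T_2=T_3$.

Let $X$ be a minimal subset for this action, and let $\mu$ be an ergodic invariant probability measure on $X$. Write $Y(x,y)=y$ and put
$$f_i=\chi(a_iY)\quad(0\le i\le3),\qquad C_J(n)=\int f_0\cdot T_1^{n_1}f_1\cdot T_2^{n_2}f_2\cdot T_3^{n_3}f_3\,d\mu .$$
For $z=(x,y)$ the sums telescope:
$$Y(T_i^{n_i}z)-Y(z)=\sum_{j\in J}e(x_j)\big(e(n_i\alpha_{j,i})-1\big).$$
Since $\sum_{i=0}^3a_i=0$, it follows that
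\begin{equation}\label{relation}
 \sum_{i=1}^3a_i\big(Y(T_i^{n_i}z)-Y(z)\big)=w_n(x)\pmod\Lambda,
\end{equation}
where
$$w_n(x)=\sum_{j\in J}e(x_j)P(\theta^{(j)}(n))\in\C.$$
For the same reason,
\begin{equation}\label{formula}
 C_J(n)=\int\chi(w_n(x))\,d\mu(x,y).
\end{equation}

\begin{prop}\label{values}
Let $n\in\Z^d$.
\begin{enumerate}
\item If $n$ is flat at every level in $J$, then $\re C_J(n)\ge0.98$.
\item Suppose that $n$ is marked at one level $j\in J$ and flat at the other levels in $J$. Then $\re C_J(n)\le0.7$. Moreover, if $U\subset\C/\Lambda$ has diameter at most $1/10$ and $A=Y^{-1}(U)$, then
$$A\cap T_1^{-n_1}A\cap T_2^{-n_2}A\cap T_3^{-n_3}A=\emptyset .$$
\end{enumerate}
\end{prop}

\begin{proof}
We have $\sum_j\ep_j=10^{-3}$. If $|w-w'|\le10^{-3}$, then $|\chi(w)-\chi(w')|\le4\pi\cdot10^{-3}<0.013$. In case (1), $|w_n(x)|\le10^{-3}$ for all $x$, and the bound follows from \eqref{formula}.

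In case (2) there is $\phi\in\T$, depending on $n$, such that
\begin{equation}\label{half}
 \big|w_n(x)-\tfrac12e(x_j+\phi)\big|\le10^{-3}\qquad\text{for all }x.
\end{equation}
Let $\kappa(t)=\re\chi(\frac12e(t))=\cos(2\pi\cos2\pi t)$. When $t$ is uniform on $\T$, the variable $\cos2\pi t$ has density at least $1/\pi$ on $(-1,1)$. Since $\kappa(t)\le0$ whenever $1/4\le|\cos2\pi t|\le3/4$, we get
$$\int_\T\kappa(t)\,dt\le1-\frac1\pi<0.682.$$
The law of $x_j$ under $\mu$ is invariant under rotation by $\alpha_{j,3}=1/N_j$, and $\kappa$ is $40$-Lipschitz. Hence, by \eqref{formula} and \eqref{half},
$$\re C_J(n)\le0.682+40/N_j+0.013<0.7 .$$

Finally, \eqref{half} shows that $w_n(x)$ has distance at least $0.499$ from $\Lambda$. If $z$ and the three points $T_i^{n_i}z$ all belonged to $A$, then the left side of \eqref{relation} would have distance at most $3/10$ from $0$. This is impossible.
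\end{proof}

\subsection{Proof of Theorem A}\

\medskip

Take $J=\N$, in either setting. Let ${\bf 1}=(1,\ldots,1)\in\Z^d$, and choose $m_j\in\iota_{j+1}(\Delta^*_{j+1})$ with positive coordinates.

By Lemma \ref{levels}, the points of $K_j+N_j{\bf 1}$ are flat at all levels. The points of $K_j+N_jm_j\subset K^*_{j+1}$ are marked at level $j+1$ and flat at all other levels. Proposition \ref{values} therefore gives
\begin{equation}\label{jump}
 \re\int\big(C_\N(n+N_j{\bf 1})-C_\N(n+N_jm_j)\big)\,d\nu_j(n)\ge0.28\qquad\text{for all } j.
\end{equation}
If $C_\N$ is replaced by any $\psi\in\I(\Z^d)$, then the integral in \eqref{jump} tends to $0$, by Lemma \ref{hasgap} and Theorem C. Hence $\|C_\N-\psi\|_\infty\ge0.14$. Setting (II) gives part (2) of the theorem, and setting (I) gives part (1) for $\ell=3$.

For $\ell>3$, use setting (I) with $f_4=\ldots=f_\ell=1$ and with the digit sets $\Delta_j\times\{0,\ldots,L_j-1\}^{\ell-3}$. These satisfy \eqref{gap}, because for $L\ge2$ and $\eta\in\T$ with $\|\eta\|\ge1/(2L)$ we have
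$$|\E_{0\le m<L}\,e(m\eta)|\le\frac1{L\sin(\pi/2L)}\le\frac1{\sqrt2}<\rho .$$
Extend ${\bf 1}$ and $m_j$ by coordinates equal to $1$. Then \eqref{jump} is unchanged, and we conclude as before. \qed

\begin{rem}
Every point used in \eqref{jump} has positive coordinates. So Theorem A remains true if all sequences are restricted to $\N^\ell$ or to $\N$.
\end{rem}

\section{Sequences of almost linear growth: Proof of Theorem B}\label{sec-B}

We work in setting (II). The sequence $(r_n)$ will enumerate a union of translates of the sets $K_j$, placed so that each term is marked at exactly one level.

\subsection{Construction of the sequence}\

\medskip

Put
$$R_j=\lceil40/\ep_{j+1}\rceil^3,\qquad b_j=\Big(\frac{\ep_j}{40}\Big)^3\prod_{t<j}c(\ep_t),\qquad\beta_j=\frac{b_j}{16R_j}.$$
These numbers do not depend on the integers $L_t$, and $|K_j^*|\ge b_jN_j$. We may therefore choose the $L_j$ so large that, besides \eqref{Lj},
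\begin{equation}\label{large}
 \beta_jL_{j+1}\ge j,\qquad\text{and}\qquad W(n)\ge1/\beta_j\ \text{ for all }n\ge\beta_jL_j .
\end{equation}
Define
$$U_j=\big\{u\in N_j\Z:\ 0<u\le N_{j+1}/4,\ \|\theta^{(j+1)}(u)\|\le\ep_{j+1}/40\big\}$$
and $S_j=K_j^*+U_j$. Then $S_j\subset(N_j/2,N_{j+1}/2)$. Let $(r_n)$ be the increasing enumeration of $S=\bigcup_{j\ge1}S_j$.

\begin{lem}\label{Sj}
\begin{enumerate}
\item Every point of $S_j$ is marked at level $j$ and flat at all other levels.
\item If $2N_j\le N\le2N_{j+1}$, then $|S_j\cap[1,N]|\ge\beta_jN$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{levels} proves (1) for all levels except $j+1$. Let $h\in K_j^*$ and $u\in U_j$. By \eqref{slow} and \eqref{Lj} we have $\|\theta^{(j+1)}(h+u)\|\le\ep_{j+1}/20$. So $h+u$ is flat at level $j+1$, by \eqref{lip}.

For (2), let $V=\max\{N_j,N/8\}$. Then $N_j\le V\le N_{j+1}/4$ and $V+N_j/2\le N$. Divide $\T^3$ into $R_j$ cubes of side at most $\ep_{j+1}/40$. Among the multiples of $N_j$ in $[0,V]$, at least $V/(N_jR_j)$ are sent by $\theta^{(j+1)}$ to the same cube. Subtracting the least of them from the others gives elements of $U_j\cap[1,V]$. Also $N_j\in U_j$, by \eqref{slow}. Thus
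$$|U_j\cap[1,V]|\ge\max\Big\{1,\frac V{N_jR_j}-1\Big\}\ge\frac V{2N_jR_j}.$$
The corresponding translates of $K_j^*$ are disjoint and lie in $[1,N]$. Together they have at least $b_jV/(2R_j)\ge\beta_jN$ points.
\end{proof}

Suppose that $2N_j\le r_n\le2N_{j+1}$. By Lemma \ref{Sj}(2) we have $n\ge\beta_jr_n\ge\beta_jL_j$. Then \eqref{large} gives $r_n\le n/\beta_j\le nW(n)$, which is the growth bound. Taking $N=2N_{j+1}$ in the same lemma, we also obtain
\begin{equation}\label{dominate}
 |S_j|\ge jN_j\ge j\,|S_1\cup\ldots\cup S_{j-1}| .
\end{equation}

\subsection{Proof of (1) and (2)}\

\medskip

The set $S_j$ is a union of {\em blocks} $K_{j-1}+N_{j-1}m$, and these blocks lie in pairwise disjoint intervals. Let $\psi\in\I(\Z)$. By Theorem C, the average of $\psi$ over a block of $S_j$ tends to $M(\psi)$ as $j\to\infty$, uniformly over the blocks.

Suppose that $r_N\in S_j$ with $j\ge2$. The set $\{r_1,\ldots,r_N\}$ consists of complete blocks and at most one incomplete block. By \eqref{dominate}, the incomplete block has at most
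$$N_{j-1}\le\frac{|S_{j-1}|}{j-1}\le\frac N{j-1}$$
points. Hence $\frac1N\sum_{n\le N}\psi(r_n)\to M(\psi)$. The remaining assertions in (1) and (2) follow from the information on $M(\psi)$ in Theorem C, since the indicator of $q\Z$ is a basic nilsequence.

\subsection{Proof of (3) and (4)}\

\medskip

For (3), let $J$ be the set of even numbers. By Lemma \ref{Sj}(1) and Proposition \ref{values}, we have $\re C_J\ge0.98$ on $S_j$ for odd $j$, and $\re C_J\le0.7$ on $S_j$ for even $j$. By \eqref{dominate}, the real parts of the averages $\frac1N\sum_{n\le N}C_J(r_n)$ have upper limit at least $0.98$ and lower limit at most $0.7$.

For (4), let $J=\N$. Partition $\C/\Lambda$ into finitely many Borel sets of diameter at most $1/10$. Their preimages under $Y$ partition $X$. By Lemma \ref{Sj}(1) and Proposition \ref{values}(2), each cell $A$ satisfies
$$A\cap T_1^{-r}A\cap T_2^{-r}A\cap T_3^{-r}A=\emptyset\qquad\text{for all }r\in S.$$
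At least one cell has positive measure. To obtain the colouring, fix $z\in X$ and colour $v\in\Z^3$ by the cell that contains $T_1^{v_1}T_2^{v_2}T_3^{v_3}z$. \qed

\section{Commutative case: Characters and unitary operators}\label{sec-comm}

It remains to prove Theorem C. From now on we fix an arbitrary digit system in $\Z^d$ with a gap. For $0\le i<j$, let $\nu_{i,j}$ be the law of $N_i\delta_{i+1}+\ldots+N_{j-1}\delta_j$. This measure is supported on $H_i=N_i\Z^d$. We have $\nu_{0,j}=\nu_j$ and
\begin{equation}\label{conv}
 \nu_{i,j}=\nu_{i,l}*\nu_{l,j}\qquad(i<l<j).
\end{equation}
The next lemma plays the part that Weyl's theorem has in \cite{HLSY}.

\begin{lem}\label{weyl}
If $\xi\in\T^d$ has infinite order, then $\int e(n\cdot\xi)\,d\nu_{i,j}(n)\to0$ as $j\to\infty$, for every $i\ge0$.
\end{lem}

\begin{proof}
Put $\eta_t=N_{t-1}\xi$, which is nonzero. The integral equals
$$\prod_{t=i+1}^j\E_{\delta\in D_t}\,e(\delta\cdot\eta_t).$$
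If $\|\eta_t\|<1/(2Q_t)$, then $\|\eta_{t+1}\|=Q_t\|\eta_t\|\ge2\|\eta_t\|$. This cannot happen for all large $t$. So by \eqref{gap}, infinitely many factors have modulus at most $\rho$.
\end{proof}

\begin{prop}\label{unitary}
Let $(U^n)_{n\in H_i}$ be a unitary representation of $H_i$. Suppose that $v$ is orthogonal to every vector that is fixed by some subgroup of finite index. Then
$$\lim_{j\to\infty}\Big\|\int U^nv\,d\nu_{i,j}(n)\Big\|=0 .$$
\end{prop}

\begin{proof}
By Bochner's theorem there is a finite positive measure $\sigma$ on the dual group $\widehat{H_i}$ with $\langle U^nv,v\rangle=\int\varphi(n)\,d\sigma(\varphi)$. Hence
\begin{equation}\label{bochner}
 \Big\|\int U^nv\,d\nu_{i,j}(n)\Big\|^2=\int_{\widehat{H_i}}\Big|\int\varphi(n)\,d\nu_{i,j}(n)\Big|^2d\sigma(\varphi).
\end{equation}
The mass $\sigma(\{\varphi\})$ is the squared norm of the projection of $v$ to the eigenspace of $\varphi$. If $\varphi$ has finite order, then this eigenspace is fixed by a subgroup of finite index, so the mass is zero. There are only countably many characters of finite order. Thus $\sigma$-almost every $\varphi$ has infinite order.

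Such a character has the form $\varphi(n)=e(n\cdot\xi)$, where $\xi\in\T^d$ has infinite order. By Lemma \ref{weyl} and dominated convergence, \eqref{bochner} tends to $0$.
\end{proof}

\section{Nilpotent case: Proof of Theorem C}\label{sec-nil}

\subsection{Connected nilsystems}\

\medskip

We first pass from the mean convergence in Proposition \ref{unitary} to uniform convergence.

\begin{prop}\label{connected}
Let $i\ge0$, let $X$ be a connected minimal nilsystem for $H_i$, and let $F\in C(X)$. Then
$$\lim_{j\to\infty}\ \sup_{x\in X}\Big|\int F(T^nx)\,d\nu_{i,j}(n)-\int F\,dm_X\Big|=0 .$$
\end{prop}

\begin{proof}
We use induction on the step $s$ of $X$, for all $i$ at once. The case $s=0$ is trivial. Let $s\ge1$, and let $Z$ be the group in Theorem \ref{facts}(2). The factor $X/Z$ is connected and minimal for $H_i$. By Lemma \ref{components} it is minimal for every $H_l$ with $l\ge i$. So the induction hypothesis applies to it with any starting index $l\ge i$.

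Convolve $F$ along $Z$ with an approximate identity made of trigonometric polynomials. This approximates $F$ uniformly by finite sums of continuous functions, each of which transforms by a character of $Z$. We may thus assume that
$$F(zx)=\varphi(z)F(x)\qquad(z\in Z,\ x\in X)$$
for some $\varphi\in\widehat Z$. If $\varphi$ is trivial, then $F$ is a function on $X/Z$ and we are done. Otherwise $\int F\,dm_X=0$.

For $l>i$ put $F_l=\int T^hF\,d\nu_{i,l}(h)$. The action commutes with $Z$, so $F_l$ also transforms by $\varphi$. Hence $|F_l|^2$ is a continuous function on $X/Z$. For $j>l$, \eqref{conv} and the Cauchy--Schwarz inequality give
$$|F_j(x)|^2=\Big|\int F_l(T^nx)\,d\nu_{l,j}(n)\Big|^2\le\int|F_l|^2(T^nx)\,d\nu_{l,j}(n).$$
Let $j\to\infty$ with $l$ fixed. The induction hypothesis yields
\begin{equation}\label{supL2}
 \limsup_{j\to\infty}\ \sup_{x\in X}|F_j(x)|^2\le\|F_l\|_{L^2(m_X)}^2 .
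\end{equation}

By Lemma \ref{components}, every function in $L^2(m_X)$ that is fixed by a subgroup of finite index in $H_i$ is constant. So $F$ is orthogonal to all such functions. By Proposition \ref{unitary}, the right side of \eqref{supL2} tends to $0$ as $l\to\infty$.
\end{proof}

\subsection{Proof of Theorem C}\

\medskip

Let $\mathcal M$ be the set of bounded sequences $\psi$ on $\Z^d$ for which \eqref{mean} holds with some number $M(\psi)$. It is a closed linear subspace of $l^\infty(\Z^d)$, and $|M(\psi)|\le\|\psi\|_\infty$. We show in three steps that it contains $\I(\Z^d)$.

\medskip

\noindent {\bf Step 1:} {\em Basic nilsequences.}

\medskip

Let $X$ be a minimal nilsystem for $\Z^d$ with $r$ components. Let $\psi(n)=F(T^nx)$, where $F\in C(X)$. Choose $i\ge1$ with $r!\mid N_i$, so that $H_i$ preserves each component. Write $X_h$ for the component that contains $T^hx$. For $j>i$ and $m\in\Z^d$, \eqref{conv} gives
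$$\int\psi(n+N_jm)\,d\nu_j(n)=\int\Big(\int F\big(T^nT^{h+N_jm}x\big)\,d\nu_{i,j}(n)\Big)d\nu_i(h).$$
The point $T^{h+N_jm}x$ lies in $X_h$. By Lemma \ref{components} and Proposition \ref{connected}, the inner integral tends to $\int F\,dm_{X_h}$, uniformly in $m$. The outer integral is a finite sum. Hence $\psi\in\mathcal M$ and
$$M(\psi)=\int F\,d\lambda,\qquad\text{where }\ \lambda=\int m_{X_h}\,d\nu_i(h).$$
The probability measure $\lambda$ does not depend on $F$, and it satisfies
\begin{equation}\label{ac}
 \nu_i(\{0\})\,m_{X_0}\le\lambda\le r\,m_X .
\end{equation}

If $X$ is connected, then $\lambda=m_X$. If $\psi\ge0$ and $\psi(0)>0$, then $F\ge0$ by minimality, and $F>0$ near $x$. Since $\nu_i(\{0\})>0$, \eqref{ac} gives $M(\psi)>0$. This proves the last two assertions of the theorem.

\medskip

\noindent {\bf Step 2:} {\em Generalized nilsequences.}

\medskip

Keep $X$ and $x$, and let $F$ be real and Riemann integrable. Given $\ep>0$, choose continuous $F^-\le F\le F^+$ with $\int(F^+-F^-)\,dm_X<\ep$. By Step 1, for all large $j$ and all $m$, the integral in \eqref{mean} lies in the interval
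$$\Big[\int F^-d\lambda-\ep,\ \int F^+d\lambda+\ep\Big].$$
By \eqref{ac}, this interval has length at most $(r+2)\ep$. Since $r$ does not depend on $\ep$, the sequence $F(T^nx)$ belongs to $\mathcal M$. By linearity and closedness, $\mathcal M$ contains all generalized nilsequences.

\medskip

\noindent {\bf Step 3:} {\em Integral combinations.}

\medskip

Let $\psi$ be as in \eqref{intcomb}. The function $\omega\mapsto M(\psi_\omega)=\lim_j\int\psi_\omega\,d\nu_j$ is measurable, and so is
$$E_j(\omega)=\sup_{m\in\Z^d}\Big|\int\psi_\omega(n+N_jm)\,d\nu_j(n)-M(\psi_\omega)\Big| .$$
We have $E_j(\omega)\le2\|\psi_\omega\|_\infty$, and $E_j(\omega)\to0$ by Step 2. Dominated convergence gives $\int E_j\,d|\sigma|\to0$. Thus \eqref{mean} holds for $\psi$, with
$$M(\psi)=\int_\Omega M(\psi_\omega)\,d\sigma(\omega).$$
Since $\mathcal M$ is closed, it contains $\I(\Z^d)$. This proves Theorem C, and with it Theorems A and B. \qed

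\end{document}
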